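\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{question*}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[The limit law of SOS level lines]{Convergence of SOS level lines\\ to the area-tilted Brownian line ensemble}
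\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the low temperature $(2+1)$-dimensional Solid-On-Solid model in an $L\times L$ box, with a hard wall and zero boundary conditions. The surface has order $\log L$ macroscopic level lines, which are pressed against the sides of the box.

We prove that the top level lines, rescaled by $L^{2/3}$ along a side and by $L^{1/3}$ across it, converge jointly to the ensemble of non-intersecting Brownian lines with geometric area tilts constructed by Caputo, Ioffe and Wachtel. This was the conjectured limit. No side-length is excluded, not even those at which a new layer emerges. We also show that the line at height $\frac{1-t}{4\beta}\log L$, $0<t<1$, lies at distance of order exactly $L^{(1-t)/3}$ from the side, as predicted by Caputo, Lubetzky, Martinelli, Sly and Toninelli. The main step is a cluster swap which writes interacting level lines as independent ones conditioned on a disconnection event. This rules out pinning between them.
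\end{abstract}
\maketitle

\section{Introduction}

The \emph{Solid-On-Solid} (SOS) model represents a crystal surface by integer heights on the square lattice. Given a finite $V\subset\Z^2$ and $\xi:\Z^2\to\Z_+$, the model with a floor and boundary condition $\xi$ is the law on functions $\eta:\Z^2\to\Z_+$ equal to $\xi$ outside $V$ given by
\[
\pi_V^\xi(\eta)\propto e^{-\beta\cH_V(\eta)}\,,\qquad \cH_V(\eta)=\sum_{zz'}|\eta_z-\eta_{z'}|\,,
\]
where the sum runs over the nearest-neighbor edges that meet $V$. We write $\hat\pi^\xi_V$ for the model without floor, in which negative heights are allowed, and $\hat\pi$ for the infinite volume limit of $\hat\pi^0_V$. Throughout, $\beta$ is a large constant and $\Lambda=\{1,\dots,L\}^2$.

Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} discovered that under $\pi^0_\Lambda$ the floor lifts the surface to a height of order $\log L$. Its shape was found by Caputo, Lubetzky, Martinelli, Sly and Toninelli~\cite{CLMST}. The surface is a stack of nested plateaux, the highest of which has height $H$ or $H-1$, where $H=\lfloor\frac1{4\beta}\log L\rfloor$. The limit shapes of the level lines are rounded at the corners and otherwise run along the sides of the box. Along these flat pieces, it was shown in~\cite{CLMST} that the maximal distance of the top line from the side is $L^{1/3+o(1)}$, and that the line $\lfloor tH\rfloor$ levels below it stays within $L^{(1-t)/3+o(1)}$.

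Heuristically, the lines near a side are ordered random walks, each penalized by the area beneath it, and the penalty grows by a factor $e^{4\beta}$ from one line to the next. Caputo, Ioffe and Wachtel~\cite{CIW1,CIW2} constructed a Brownian line ensemble with these features, which has since been the candidate for the limit. This leaves the following problem.

\begin{question*}
Consider the level lines of $\pi^0_\Lambda$ along a flat piece of their limit shape.
\begin{enumerate}[(i)]
\item Do the top lines, rescaled by $(L^{2/3},L^{1/3})$, have a joint limit in law?
\item If so, is it the area-tilted Brownian ensemble?
\item Is $(1-t)/3$ the true exponent for the intermediate lines?
\end{enumerate}
\end{question*}
We answer all three parts in the affirmative.

\subsection{Main results}
A \emph{$j$-contour} is a loop of dual bonds with heights at least $j$ along its inner boundary and at most $j-1$ along its outer boundary. Let $\fh$ be the largest $j$ for which there is a $j$-contour longer than $(\log L)^2$. Let $\Gamma_j$ be the $j$-contour that encloses the largest area. Its position above the point $x$ of the bottom side is measured by
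\[
\rho_j^-(x)=\min\{y\le L/2:(x,y)\in\Gamma_j\}\,,\qquad \rho_j^+(x)=\max\{y\le L/2:(x,y)\in\Gamma_j\}\,,
\]
both set to $\infty$ if there is no such $y$. The scales attached to level $j$ are
\begin{equation}\label{scales}
N_j=\frac1{\hat\pi(\eta_0=j)}\asymp e^{4\beta j}\,,\qquad v_j=(\sigma^2N_j)^{1/3}\,,\qquad w_j=\frac{v_j^2}{\sigma^2}\,.
\end{equation}
Here $\sigma^2=\sigma^2(\beta)>0$ is the variance per unit length of a single horizontal level line (see Proposition~\ref{one}). For $j=H-O(1)$ one has $v_j\asymp L^{1/3}$ and $w_j\asymp L^{2/3}$. If $\tau$ is the surface tension defined in~\cite[Section~3]{CLMST}, the flat piece of the limit shape of $\Gamma_j$ begins at distance $(1+o(1))\beta\tau(0)N_j$ from the corners. We therefore set
\[
I_j^\e=\big\{x\in\Z:\ \min(x,L-x)\ge(1+\e)\beta\tau(0)N_j\big\}\,.
\]
Near the critical side-lengths, $\fh$ need not be concentrated on one value. To cover these too, call a sequence of pairs $(L,h)$ with $L\to\infty$ \emph{admissible} if $\liminf\pi^0_\Lambda(\fh=h)>0$.

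The limit is defined as follows. Let $\lambda=e^{4\beta}$. Let $X^{k,T}$ consist of $k$ standard Brownian bridges from $0$ to $0$ on $[-T,T]$, conditioned on $X_1>\dots>X_k>0$ in $(-T,T)$ and reweighted by
\begin{equation}\label{tilt}
\exp\Big(-\sum_{i=1}^k\lambda^{i-1}\int X_i(t)\,dt\Big)\,.
\end{equation}
By~\cite{CIW2}, as $k,T\to\infty$ this converges to a stationary ensemble $X=(X_1>X_2>\dots)$ on $\mathbb R$.

\begin{maintheorem}[Limit Law]\label{thm1}
Fix $\beta$ large enough and $\e>0$. Let $(L,h)$ be admissible and let $x_L\in I^\e_h$. For all $n\ge1$ and $T_0>0$, the measures $\pi^0_\Lambda(\,\cdot\mid\fh=h)$ can be coupled with $X$ so that, for both signs,
\[
\max_{1\le i\le n}\ \sup_{|t|\le T_0}\Big|\frac{\rho^\pm_{h+1-i}(x_L+tw_h)}{v_h}-X_i(t)\Big|\longrightarrow0\qquad\text{in probability.}
\]
\end{maintheorem}

\begin{remark}
The midpoint of the side lies in $I_h^\e$ for small $\e$. Hence, with no conditioning and as $L\to\infty$ through all integers, the curves $t\mapsto v_\fh^{-1}\rho^\pm_{\fh+1-i}(\lfloor L/2\rfloor+tw_\fh)$, $i\ge1$, converge to $X$.
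\end{remark}

The second result concerns all levels at once.

\begin{maintheorem}[Cascade of Scales]\label{thm2}
Fix $\beta$ large enough, $\e>0$ and an admissible sequence $(L,h)$. There are $c,C>0$ such that for large $L$ and all $1\le j\le h$, $x\in I_h^\e$ and $s\ge1$,
\begin{align}
\pi^0_\Lambda\big(\rho_j^-(x)<v_j/s\mid\fh=h\big)&\le Cs^{-c}\,,\label{lowtail}\\
\pi^0_\Lambda\big(\rho_j^+(x)>sv_j\mid\fh=h\big)&\le Ce^{-cs^{3/2}}+Ce^{-cj^2}\,.\label{uptail}
\end{align}
In particular, if $0<t<1$ and $j=H-\lfloor tH\rfloor$, then $L^{-(1-t)/3}\rho^\pm_j(x)$ is tight in $(0,\infty)$.
\end{maintheorem}

The new part of Theorem~\ref{thm2} is \eqref{lowtail}. An upper tail of the form \eqref{uptail} is due to Chen, Hegde, Kim and Serio~\cite{CHKS}. We need it for Theorem~\ref{thm1} and include a short proof, so that our argument does not rely on~\cite{CHKS}.

\subsection{Related work}
Caddeo, Kim and Lubetzky~\cite{CKL} proved that the top line is at distance at least of order $L^{1/3}$ from the side. They also obtained a Ferrari--Spohn limit in a mesoscopic box whose boundary conditions force a single line, following the analysis of critical prewetting in the Ising model~\cite{IOSV}. The closest work to ours is~\cite{CHKS}. Besides upper tails at every level, it proves that the rescaled maximum and minimum of each of the top $n$ lines over an interval of length $O(L^{2/3})$ are tight in $(0,\infty)$, for fixed $n$. Tightness of the paths and the identification of the limit are left open there, and are described as ongoing work.

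Chen and Lubetzky~\cite{CL1} found the limit law for the $|\nabla\phi|^p$ models with $p>1$. In those models different lines live on different scales, and they converge to independent Ferrari--Spohn diffusions. In~\cite{CL2} they extended the shape theorem of~\cite{CLMST} to all side-lengths. The ensemble $X$ was studied further in~\cite{BCG,CG,DLZ}, and Hegde, Kim and Serio~\cite{HKS} showed that it is the limit of ordered area-tilted random walks.

What distinguishes SOS lines from such walks is an interaction, with one another and with the boundary, which has no definite sign and could pin them together. Ioffe, Shlosman and Toninelli~\cite{IST} excluded pinning of one line to a flat boundary. For several lines, Caputo, Martinelli and Toninelli~\cite[Theorem~4.1]{CMT} bounded the partition function of a staircase by the product of those of its steps. Our Lemma~\ref{swap} can be viewed as an identity behind an inequality of that type. For subcritical FK percolation, convergence of several interfaces to non-intersecting Brownian bridges was proved by D'Alimonte~\cite{DA}.

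We do not treat the fluctuations along the curved parts of the limit shape (see~\cite{DLZ2} for a one-dimensional model of these). For lines whose depth $h-j$ diverges we obtain the exact scale, but not a limit law.

\subsection{On the interaction between level lines}
We never expand the interaction. Take a surface with $k$ lines in a mesoscopic box, together with an independent flat surface. Sheffield's cluster swapping~\cite{Sh} moves the lowest line from the first surface to the second. The outcome is \emph{exactly} a pair of independent surfaces, with $k-1$ lines and with one line, conditioned on a disconnection event. That event is very likely when the independent lines keep apart. It is very unlikely when they cross, because the flat surface would then need a large defect. In the diffusive limit it therefore becomes the event of non-intersection. The swap respects the floor, so each line keeps its own area tilt.

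To pass to $\pi_\Lambda^0$, we condition the $k$ lines to avoid the lower half-plane, through an event that depends only on the heights there. The resulting reference surface is still an SOS measure in the upper half-plane. It can be compared with the true surface by disagreement percolation, in the spirit of van den Berg~\cite{vdB}. One inequality uses only that the true heights vanish outside $\Lambda$. For the other we shift the reference slightly, to make room for the lower lines, and compare between two random places where its lines are unusually high. This last device comes from the work of Caputo and Ganguly~\cite{CG} on the uniqueness of $X$; see also~\cite{HKS}.

\section{General tools}

\subsection{Preliminaries}
We use the contours of~\cite[Section~2.1]{CLMST}. Their splitting rule amounts to calling two sites \emph{adjacent} if they are nearest neighbors or differ by $\pm(1,1)$. Paths, circuits and clusters refer to this triangular adjacency, and a $*$-path may use both diagonals. Distances and diameters are in the sup norm. A contour $\gamma$ has interior $\Lambda_\gamma$. Its inner and outer vertex boundaries $\Delta_\gamma^+$ and $\Delta^-_\gamma$ are both connected. It is a \emph{negative} $j$-contour if $\eta<j$ on $\Delta^+_\gamma$ and $\eta\ge j$ on $\Delta^-_\gamma$.

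When the boundary condition is smaller than $j$, let $O_j$ be the infinite cluster of $\{\eta<j\}$. Then $O_j\subset O_{j+1}$, and $O_j$ contains the outer boundary of $\Gamma_j$. For a connected set $A$, let $\cE_j(A)$ be the event that some $j$-contour surrounds $A$. It equals $\{O_j\cap A=\emptyset\}$ and is increasing.

The SOS measures satisfy the FKG inequality and increase stochastically with the boundary condition and with the floor. A law on height functions is \emph{Gibbs in $W$} if its conditional law given $\eta=\xi$ off $W$ is $\pi^\xi_W$. This property survives mixtures, and conditioning on events determined off~$W$.

Constants $c,C>0$ may depend on $\beta$, $\e$ and the admissible sequence, unless they are called absolute. ``W.h.p.'' means with probability at least $1-Ce^{-c(\log L)^2}$.

\subsection{Known results}
Statement numbers in~\cite{CIW2,CLMST} refer to the arXiv versions. By~\cite[Proposition~3.9]{Dyn} and~\cite[Lemma~2.4]{CLMST}, there is an absolute constant $C_0$ such that
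\begin{equation}\label{spike}
\hat\pi^0_V(\eta_z\ge j)\le C_0\lambda^{-j}\,,\qquad\text{and}\qquad \lim_{j\to\infty}\lambda^{-j}N_j\in(0,\infty)\,.
\end{equation}

The next statement is the cluster expansion of~\cite[Lemma~2.16]{CLMST} (see also~\cite[Lemma~A.2]{Dyn}), followed by~\cite[Proposition~A.1]{CLMST} applied on each side of the contour with $L=\lceil\lambda^j\rceil$. For a finite $G\subset\Z^2$, let $d(G)$ be the size of the smallest connected set of bonds containing all boundary bonds of $G$.

\begin{proposition}\label{expansion}
Let $R$ be a rectangle with boundary values $j-1$ and $j$ that induce a single open contour. Let $Z(\gamma)$ and $\hat Z(\gamma)$ be the partition functions, with and without floor, of the configurations in which this contour is $\gamma$. Then
\[
\hat Z(\gamma)=\hat Z_R^0\exp\Big(-\beta|\gamma|+\sum_{G\subset R}\phi(G;\gamma)\Big)\,,
\]
where $\hat Z^0_R$ is the partition function of $\hat\pi^0_R$. The function $\phi$ is translation invariant, depends on $\gamma$ only through $G\cap\Delta^\pm_\gamma$, and vanishes unless $G$ is connected and meets $\Delta^+_\gamma\cup\Delta^-_\gamma$. It satisfies $|\phi(G;\gamma)|\le e^{-(\beta-\beta_0)d(G)}$ with $\beta_0$ absolute. Moreover, if $R_\gamma^-$ is the part of $R$ on the low side of $\gamma$, then
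\[
Z(\gamma)=\hat Z(\gamma)\exp\big(-\hat\pi(\eta_0>j)|R|-|R^-_\gamma|/N_j+o(1)\big)
\]
as $j\to\infty$, uniformly over $|R|\le N_j^{4/3+1/40}$ and $|\partial R|+|\gamma|\le N_j^{2/3+1/40}$.
\end{proposition}

Let $Q_a$ be the square of side $aL$ concentric with $\Lambda$. For small fixed $\e$, let $\mathsf F_j=I^\e_j\times[L^{1/3+\e},\frac23L]$.

\begin{proposition}[\cite{CLMST}]\label{shape}
The following hold under $\pi^0_\Lambda$.
\begin{enumerate}[(i)]
\item W.h.p.\ $\fh\in\{H-1,H\}$ and $\cE_\fh(Q_{0.8})$ occurs.
\item W.h.p.\ $\cE_{H-1}(\mathsf F_{H-1})$ occurs.
\item If $(L,H)$ is admissible, there are connected sets $\mathsf S\subset Q_{0.6}$ and $\mathsf K\supset Q_{0.8}$ such that $\cE_{H-1}(\mathsf K)$ occurs w.h.p.\ and, uniformly over regions $\mathsf K\subset V\subset\Lambda$, the event $\cE_H(\mathsf F_H\cup Q_{0.8})$ occurs w.h.p.\ under $\pi_V^{H-1}(\,\cdot\mid\cE_H(\mathsf S))$.
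\end{enumerate}
\end{proposition}
In the numbering of~\cite{CLMST}, item (i) combines Proposition~4.1, Corollary~2.10 and Theorem~2 with Step~1 of Section~4.2, which applies near the critical point as noted in Section~4.4. Item (ii) is Theorem~6.2 with $n=1$. In item (iii), admissibility excludes the subcritical regime by Proposition~4.6. The statement is then Theorem~6.2 with $n=1$ together with Proposition~6.5 with $n=0$ and $m=2$. The set $\mathsf S$ is the critical Wulff droplet, whose side is at most about $L/2$.

Finally, consider $k$ Brownian bridges on an interval with ordered endpoints, conditioned to be ordered and to stay above a continuous floor, and reweighted by \eqref{tilt}. Call this a \emph{tilted polymer}. Zero endpoints are defined by a limit.

\begin{proposition}[{\cite[Lemma~2.2 and Theorem~1.5]{CIW2}}]\label{ciw}
A tilted polymer increases stochastically with its endpoints and its floor. As $k,T\to\infty$, $X^{k,T}$ converges in law to $X$, for the topology of uniform convergence of finitely many lines on compact sets.
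\end{proposition}
In~\cite{CIW2} floors are non-negative. Adding a constant to all the data removes this restriction.

\subsection{Thin sets and Peierls estimates}
We will superimpose the thermal defects of several surfaces, so we need a notion of smallness that is stable under unions.

\begin{definition}
Let $r$ be a positive integer. A set $D$ is \emph{$r$-thin in $W$} if $D\cap W$ can be covered by lattice squares so that, for every $*$-path of $r$ sites starting in $W$, the sides of the squares that it meets add up to at most $r/10$. Sides are counted in sites.
\end{definition}

\begin{lemma}\label{union}
If $D_1,\dots,D_9$ are $r$-thin in $W$, then $W\cap\bigcup_iD_i$ contains no path of diameter at least $r$.
\end{lemma}
\begin{proof}
Otherwise two sites of $W$ at distance at least $r$ are joined in the union of all the covering squares. Take a shortest $*$-path between them in this union. It has at most $m$ sites in any of the squares of side $m$, since otherwise it could be shortened. Counting its first $r$ sites gives $r\le9r/10$, which is absurd.
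\end{proof}

Let $D^-_j(\eta)$ be the union of the finite clusters of $\{\eta<j\}$. Let $D_j^+(\eta)$ be the union of the clusters of $\{\eta\ge j\}$ of diameter less than $\lambda^j$.

\begin{lemma}\label{peierls}
Let $V$ be finite with connected complement, let $j\ge1$, and suppose that all clusters of $\{\xi\ge j\}\setminus V$ and of $\{\xi<j\}\setminus V$ are infinite. Under $\pi^\xi_V$, each of $D^\pm_j$ is $r$-thin in $W$ with probability at least $1-|W|e^{-r}$. The same holds for $D_H^-$ and $D^+_{H+1}$ under $\pi_V^{H-1}(\,\cdot\mid\cE_H(\mathsf S))$.
\end{lemma}
\begin{proof}
Fix a contour $\gamma$ with $\Lambda_\gamma\subset V$ and condition on the heights off $\Lambda_\gamma$. If $\gamma$ is a negative $j$-contour, raising $\Lambda_\gamma$ by one lowers the energy by $|\gamma|$. So this event has probability at most $e^{-\beta|\gamma|}$.

For a $j$-contour we argue as in~\cite[Proposition~2.7]{CLMST}. We may assume $\eta<j$ on $\Delta_\gamma^-$. Let $Z^{(i)}$ be the partition function in $\Lambda_\gamma$ with floor, boundary condition $i$ and the constraint $\eta\ge i$ on $\Delta^+_\gamma$. Without the floor it would not depend on $i$. Hence, by FKG and \eqref{spike},
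\[
\frac{\bbP(\eta\ge j\text{ on }\Delta_\gamma^+)}{\bbP(\eta\ge j-1\text{ on }\Delta^+_\gamma)}=e^{-\beta|\gamma|}\frac{Z^{(j)}}{Z^{(j-1)}}\le\frac{e^{-\beta|\gamma|}}{\hat\pi^{j-1}_{\Lambda_\gamma}(\eta\ge0)}\le e^{-\beta|\gamma|+2C_0\lambda^{-j}|\Lambda_\gamma|}\,.
\]
If $\Lambda_\gamma$ has diameter less than $\lambda^j$, then $|\Lambda_\gamma|\le\lambda^j|\gamma|$ and the bound is at most $e^{-\beta|\gamma|/2}$.

Both estimates remain true given $\cE_H(\mathsf S)$, for $j=H$ and $j=H+1$ respectively. Indeed, raising heights preserves this event, and when $\eta\ge H$ on $\Delta_\gamma^+$ it is determined off $\Lambda_\gamma$.

Now fix a sign. Among the outer contours of the clusters forming $D^\pm_j$, keep those not surrounded by another. They have disjoint interiors, and the event defining each of them is determined off the interiors of the others. So any given family is kept with probability at most $\prod e^{-\beta|\gamma|/2}$. Cover each $\Lambda_\gamma$ by a square $B_\gamma$ of side $|\gamma|$. For a $*$-path $P$ of $r$ sites, let $\Sigma$ be the total length of the kept contours for which $B_\gamma$ meets $P$. For large $\beta$,
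\[
\mathbb E\,e^{50\Sigma}\le\prod_{\gamma:\,B_\gamma\cap P\ne\emptyset}\big(1+e^{(50-\beta/2)|\gamma|}\big)\le e^{r/2}\,.
\]
Thus $\bbP(\Sigma>r/10)\le e^{-9r/2}$, and there are at most $|W|8^r$ paths.
\end{proof}

\subsection{A comparison lemma}

\begin{lemma}\label{compare}
Let $\eta,\eta'$ be independent and Gibbs in a finite set $W$, and let $U\subset W$. Let $p$ be the probability that a path in $\{\eta'>\eta\}$ joins $U$ to $W^c$. Then the two laws have a coupling in which $\eta'\le\eta$ on $U$ with probability at least $1-p$. The same is true if the conditional law of $\eta$ in $W$ has a higher floor at some sites.
\end{lemma}
\begin{proof}
Let $S$ be the union of the clusters of $\{\eta'>\eta\}$ that meet $W^c$. Let $V$ be the set of sites of $W$ that are neither in $S$ nor adjacent to it. For each $V_0$, the event $\{V=V_0\}$ is determined by the two fields off $V_0$, and on this event $\eta'\le\eta$ at all outside neighbors of $V_0$. Resample both fields in $V$ with a monotone coupling. This preserves the marginals and gives $\eta'\le\eta$ off $S$.
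\end{proof}

The \emph{collar} of a rectangle is the set of its sites within distance $r+1$ of its complement. A path that starts in the rectangle off the collar and leaves the rectangle contains a path of diameter $r$ in the collar. We will usually bound $p$ by showing that, in a collar, $\{\eta'>\eta\}$ is covered by at most nine thin sets.

\section{Local law of several level lines}\label{sec:local}

\subsection{The staircase ensemble}
Let $R=([-M,M]\times[1-10M,10M])\cap\Z^2$, and for integers $a,b$ let
\[
\mathbb U_{a,b}=\{(x,y):x<0,\ y>a\}\cup\{(x,y):x\ge0,\ y>b\}\,.
\]

\begin{definition}
Fix $j\ge k\ge1$ and integers $M\ge a_1>\dots>a_k\ge-M$. A \emph{staircase} is a height function $\eta\ge0$ that equals $j-k+\sum_i\one_{\mathbb U_{a_i,b_i}}$ off $R$, for some integers $9M\ge b_1>\dots>b_k\ge-9M$. The \emph{staircase ensemble} with top level $j$ is the law on staircases
\begin{equation}\label{nu}
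\nu_{j,k}(\eta)\propto\exp\Big(-\beta\cH_R(\eta)+(M+\tfrac12)\sum_{i=1}^k\frac{b_i}{N_{j+1-i}}\Big)\,.
\end{equation}
\end{definition}

The right endpoints $b_i$ are random, which spares us local limit theorems. As a mixture of SOS measures, $\nu_{j,k}$ is Gibbs in $R$. For $1\le i\le k$ there is one open contour at level $j+1-i$, which joins the two vertical sides of $R$. We call it the \emph{$i$-th line}. Let $A_l(\eta)$ be the set of sites above the line at level $l$, extended horizontally outside $R$. Put $A_l=\Z^2$ if $l$ is at most the lowest boundary height, and $A_l=\emptyset$ if $l$ exceeds the highest. We use the same convention for constant boundary conditions. If $20M<\lambda^l$, as will always be the case, then
\begin{equation}\label{defects}
\{\eta\ge l\}\setminus A_l(\eta)\subset D_l^+(\eta)\,,\qquad \{\eta<l\}\cap A_l(\eta)\subset D^-_l(\eta)\,.
\end{equation}
Lemma~\ref{peierls} applies to these sets, by conditioning on the $b_i$. Convergence of a line to a continuous function will mean convergence to its graph in Hausdorff distance.

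The behavior of one line follows from standard renewal arguments, given in the Appendix.

\begin{proposition}\label{one}
There is $\sigma=\sigma(\beta)>0$ with the following properties. Let $M\le N_j^{2/3+1/100}$ be large, let $\gamma$ be the line of $\nu_{j,1}$, and set $P(x)=a_1+\sigma^2(x^2-M^2)/(2N_j)$.
\begin{enumerate}[(a)]
\item For $0\le z\le M$, one has $\nu_{j,1}\big(\max_{(x,y)\in\gamma}|y-P(x)|>z\big)\le Ce^{-cz^2/M}$.
\item As $M\to\infty$, the image of $\gamma$ under $(x,y)\mapsto\big(x/M,\,(y-P(x))/(\sigma\sqrt M)\big)$ converges in law to a standard Brownian motion on $[-1,1]$ started from $0$ at time $-1$.
\end{enumerate}
\end{proposition}

\subsection{Main result}
Fix $k$ and $T\ge2$. Let $u\to\infty$ and $j\to\infty$ with $(u/v_j)^3\to\theta\in[0,1]$. Set
\begin{equation}\label{regime}
M=\lfloor Tu^2/\sigma^2\rfloor\,,\qquad a_i=\lfloor-iu\rfloor\,,\qquad r=\lceil\sqrt u\,\rceil\,,
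\end{equation}
and rescale the plane by $(x,y)\mapsto(\sigma^2x/u^2,\,y/u)$. With independent standard Brownian motions $B_i$, let
\[
Y_i(t)=-i+B_i(t+T)+\tfrac12\theta\lambda^{i-1}(t^2-T^2)\,,\qquad|t|\le T\,.
\]

\begin{theorem}\label{several}
The rescaled lines of $\nu_{j,k}$ converge jointly in law to $(Y_1,\dots,Y_k)$ conditioned on $Y_1>\dots>Y_k$ throughout $[-T,T]$.
\end{theorem}

The proof is an induction on $k$ based on cluster swapping~\cite[Chapter~8]{Sh}. We recall the construction. For two height functions $\eta,\eta'$ and a nearest-neighbor edge $e=zz'$ meeting $R$, put
\[
E_e=|\eta_z-\eta_{z'}|+|\eta'_z-\eta'_{z'}|\,,\qquad E_e^\times=|\eta_z-\eta'_{z'}|+|\eta'_z-\eta_{z'}|\,.
\]
A \emph{triple} $(\eta,\eta',m)$ consists of the two functions and integers $m_e\ge E_e$. Given the functions, we take the $m_e$ independent with probabilities proportional to $e^{-\beta m_e}$. In the law of the triple, the factor $e^{-\beta\cH_R(\eta)-\beta\cH_R(\eta')}$ is then replaced by $\prod_ee^{-\beta m_e}$.

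Call $e$ \emph{open} if $m_e<E^\times_e$. By convexity, $E_e^\times\le E_e$ unless $(\eta_z-\eta'_z)(\eta_{z'}-\eta'_{z'})>0$. Hence $\eta-\eta'$ has a constant nonzero sign along any path of open edges. Let $S$ be a set of sites that no open edge leaves, and exchange $\eta$ and $\eta'$ on $S$. This interchanges $E_e$ and $E_e^\times$ on the edges leaving $S$, where both are at most $m_e$, and changes neither of them elsewhere. So we obtain a triple with the same $m$ and the same open edges. Non-negativity of both functions is preserved as well.

Let $k\ge2$, and let $g=j+1-k$ be the level of the lowest line. Let $\bbP$ be the law of the triple $(\zeta,\zeta',m)$ in which $\zeta\sim\nu_{j,k-1}$ has endpoints $(a_i,b_i)_{i<k}$, and $\zeta'\sim\nu_{g,1}$ is independent with endpoints $(a_k,b_k)$. Let $B=\Z^2\setminus(R\cup\mathbb U_{a_k,b_k})$. Let $S$ consist of $B$ and all sites joined to it by open edges, and define
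\[
\cI=\{b_k<b_{k-1}\}\cap\{S\setminus R=B\}\,.
\]

\begin{lemma}\label{swap}
Let $(\eta,\eta')$ equal $(\zeta',\zeta)$ on $S$ and $(\zeta,\zeta')$ off $S$. Under $\bbP(\,\cdot\mid\cI)$, the pair $(\eta,\eta')$ has law $\nu_{j,k}\otimes\pi^g_R$.
\end{lemma}
\begin{proof}
On $\cI$ we have $(\zeta,\zeta')=(g,g-1)$ on $B$, and $\zeta'=g$ on the rest of $R^c$. So $\eta$ is a staircase with endpoints $(a_i,b_i)_{i\le k}$, and $\eta'=g$ off $R$.

Conversely, take any triple $(\eta,\eta',m)$ with such boundary values, and define $S$ from it in the same way. Outside $R$ we have $\eta<\eta'$ exactly on $B$. Open edges preserve this inequality, so $S\setminus R=B$ automatically. Exchanging on $S$ therefore gives a triple in $\cI$.

An exchange does not alter $S$, so the two maps are inverse to each other. They preserve $m$ and the $b_i$, and hence the weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{several}]
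By \eqref{scales}, \eqref{spike} and Proposition~\ref{one}(b), the rescaled line of $\nu_{j+1-i,1}$ started from $a_i$ converges to $Y_i$. This settles $k=1$.

Let $k\ge2$. By induction and Skorokhod's representation, we may assume that the rescaled lines of $\zeta$ and $\zeta'$ converge almost surely to $(Y_1,\dots,Y_{k-1})$ and $Y_k$. Here the first $k-1$ are conditioned to be ordered, and $Y_k$ is independent of them. The gap $\mathsf g=\min(Y_{k-1}-Y_k)$ is almost surely nonzero, and is positive with positive probability. We claim that
\begin{equation}\label{Igap}
\bbP\big(\cI\,\triangle\,\{\mathsf g>0\}\big)\to0\,.
\end{equation}
By Lemma~\ref{peierls}, with probability tending to one the sets $D_l^\pm(\zeta)$ and $D_l^\pm(\zeta')$, $g\le l\le j$, are $r$-thin in $R$. By Lemmas~\ref{peierls} and~\ref{swap}, the probability that $\cI$ occurs and one of $D_l^\pm(\eta)$, $D^\pm_l(\eta')$ is not thin also tends to zero. We discard these exceptional events.

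Suppose that $\mathsf g>0$. For large $u$ we have $b_k<b_{k-1}$, and the sets $A_g(\zeta')^c$ and $A_{g+1}(\zeta)$ are more than $2r$ apart. If $\cI$ fails, a path in $\{\zeta>\zeta'\}$ leads from $B\subset A_g(\zeta')^c$ to a site of $R^c\setminus B$. At that site $\zeta>g$, so it belongs to $A_{g+1}(\zeta)$. The path thus contains a path of diameter $r$ in $A_g(\zeta')\setminus A_{g+1}(\zeta)$. At each site of the latter, $\zeta\ge g+1$ or $\zeta'<g$. By \eqref{defects} it lies in $D^+_{g+1}(\zeta)\cup D_g^-(\zeta')$, contrary to Lemma~\ref{union}.

Suppose that $\mathsf g<0$. For large $u$, the set $R\cap A_{g+1}(\zeta)\setminus A_g(\zeta')$ contains a path of diameter $r$. On this path $\zeta>g>\zeta'$, except at sites of $D^-_{g+1}(\zeta)\cup D^+_g(\zeta')$. If $\cI$ occurs, then $\eta'_z\in\{\zeta_z,\zeta'_z\}$ for every $z$. So the other sites of the path lie in $\{\eta'\ne g\}=D^-_g(\eta')\cup D^+_{g+1}(\eta')$. This again contradicts Lemma~\ref{union}, and \eqref{Igap} follows.

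Hence the lines of $(\zeta,\zeta')$ under $\bbP(\,\cdot\mid\cI)$ have the asserted limit. It remains to see that they are close to the lines of $\eta$. At every site
\[
\one_{\eta\ge l}+\one_{\eta'\ge l}=\one_{\zeta\ge l}+\one_{\zeta'\ge l}\,.
\]
By \eqref{defects}, the indicators of the four sets $A_l$ satisfy the same identity off eight thin sets. For $l>g$ we have $A_l(\eta')=A_l(\zeta')=\emptyset$, so $A_l(\eta)\triangle A_l(\zeta)$ contains no path of diameter $r$. Since $A_g(\eta')=A_g(\zeta)=\Z^2$, the same is true of $A_g(\eta)\triangle A_g(\zeta')$. In each of these pairs, both sets and their complements are infinite and connected. So each set lies within distance $r$ of the other, and likewise for the complements. The corresponding lines are therefore within Hausdorff distance $r+1=o(u)$.
\end{proof}

\subsection{Adding a side boundary}
Let $f(t)=-(k+1)(|t|-T+1)_+$. Let $Z^{k,T}$ be $(Y_1,\dots,Y_k)$ conditioned on
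\[
Y_1>\dots>Y_k>f\ \text{ on }[-T,T]\,,\qquad Y_1(T)<0\,.
\]
Its lines are positive on $[-T+1,T-1]$ and negative at $\pm T$.

\begin{corollary}\label{wall}
In the regime \eqref{regime} there is a law $\nu^*_{j,k}$, with bounded density with respect to $\nu_{j,k}$, which is Gibbs in $R\cap\{y\ge1\}$ and whose rescaled lines converge in law to $Z^{k,T}$. If $\theta=1$ then, in the sense of stochastic domination on $[-T+1,T-1]$,
\begin{equation}\label{sandwich}
X^{k,T-1}\preceq Z^{k,T}\preceq X^{k,T}\,.
\end{equation}
\end{corollary}
\begin{proof}
Let $R_f$ be the set of sites of $R$ that lie, after rescaling, on or below the graph of $f$. Condition $\nu_{j,k}$ on the event that $b_1<0$ and that $R_f\cap\{\eta\ge j+1-k\}$ contains no path of diameter $r$. This event is determined off $R\cap\{y\ge1\}$.

If $\min(Y_k-f)>0$ in the limit, then $R_f$ lies below the lowest line, and with probability tending to one there is no such path, by \eqref{defects} and Lemmas~\ref{union} and~\ref{peierls}. If $\min(Y_k-f)<0$, the sites just above the lowest line provide one. The remaining case, like $Y_1(T)=0$, has probability zero. So in the limit of Theorem~\ref{several} we are conditioning on $\{Y_k>f,\ Y_1(T)<0\}$, which has positive probability. This proves the first assertion.

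Let $\theta=1$. By the Cameron--Martin formula, the density of $Y_i$ with respect to Brownian motion is proportional to
\[
\exp\Big(\lambda^{i-1}\int_{-T}^Tt\,dY_i\Big)=\exp\Big(\lambda^{i-1}T\big(Y_i(T)+Y_i(-T)\big)-\lambda^{i-1}\int_{-T}^TY_i\,dt\Big)\,.
\]
Given its endpoints, $Z^{k,T}$ is therefore a tilted polymer with negative endpoints and floor $f\le0$. Given its values at $\pm(T-1)$, its middle part is a tilted polymer with positive endpoints and floor $0$. Both inequalities now follow from Proposition~\ref{ciw}.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec:cascade}

Fix an admissible sequence, so that $h\in\{H-1,H\}$. We may take $\e\le1/200$. We first replace $\{\fh=h\}$ by an event that does not involve the lower half of the box. Let $\cP$ be the event that $\{\eta\ge H\}\cap\{y>L/2\}$ contains a path of diameter at least $L/10$. It implies $\fh\ge H$ and is implied by $\cE_H(Q_{0.8})$. By Proposition~\ref{shape}(i), it coincides w.h.p.\ with $\{\fh=H\}$. Set
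\[
\mu=\pi^0_\Lambda(\,\cdot\mid\cP)\ \text{ if }h=H\,,\qquad\mu=\pi^0_\Lambda(\,\cdot\mid\cP^c)\ \text{ if }h=H-1\,.
\]
Then $\mu$ is within $Ce^{-c(\log L)^2}$ of $\pi^0_\Lambda(\,\cdot\mid\fh=h)$ in total variation, and it suffices to prove both theorems for $\mu$. This measure is Gibbs in $\Lambda\cap\{y\le L/2\}$. Since $\mu\le C\pi^0_\Lambda$, Lemma~\ref{peierls} holds for it up to a constant factor. Note also that $\{\eta<j\}=O_j\cup D_j^-$, and that w.h.p.\ $\{\eta>h\}=D^+_{h+1}$.

\subsection{An intermediate step: a rough bound}

\begin{lemma}\label{rough}
Under $\mu$, w.h.p.\ every $\Gamma_j$, $1\le j\le h$, surrounds $\mathsf F_h\cup Q_{0.8}$. For $1\le j\le h$ and $x\in I_h^\e$,
\[
\mu\big(O_j\text{ meets }\{x\}\times[N_j^{1/3+1/100},\tfrac23L]\big)\le Ce^{-cj^2}\,.
\]
\end{lemma}
\begin{proof}
For the first assertion we must show that w.h.p.\ $O_h$ misses $\mathsf F_h$. If $h=H-1$ this is Proposition~\ref{shape}(ii). For $h=H$ we deduce it from item (iii), in a way that covers the critical side-lengths (see also~\cite{CL2}). Thin will mean $\lceil(\log L)^2\rceil$-thin in $\Lambda$.

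Let $\cC$ be the event that a circuit of $\{\eta\ge H\}$ in $Q_{0.7}$ surrounds $Q_{0.6}$. It implies $\cE_H(\mathsf S)$ and $\fh\ge H$. It holds whenever $\cE_H(Q_{0.8})$ holds and $D_H^-$ is thin. Thus we may replace $\mu$ by $\pi^0_\Lambda(\,\cdot\mid\cC)$. Let $V\supset\mathsf K$ be the interior of a contour in $\Lambda$. Under $\pi_V^{H-1}(\,\cdot\mid\cE_H(\mathsf S))$, Proposition~\ref{shape}(iii) and Lemma~\ref{peierls} show that w.h.p.\ $\cC$ and $\cE_H(\mathsf F_H)$ occur and $\{\eta>H\}=D^+_{H+1}$ is thin. The same is then true under $\pi^{H-1}_V(\,\cdot\mid\cC)$.

Sample $\eta\sim\pi^0_\Lambda(\,\cdot\mid\cC)$. Let $V$ be the interior of $\Gamma_{H-1}$, which w.h.p.\ contains $\mathsf K$. Reset $\eta$ to $H-1$ off $V$; this can only enlarge $O_H$. Given $V$, the law of $\eta$ is $\pi_V^{H-1}(\,\cdot\mid\cC)$ with the floor raised to $H-1$ on the inner boundary of $V$. Let $\eta'\sim\pi^{H-1}_V(\,\cdot\mid\cC)$ be conditionally independent of $\eta$. The two fields agree off $V$. Within $Q_{0.8}$, w.h.p.\ $\{\eta'>\eta\}$ is covered by the thin sets $D_H^-(\eta)$ and $D^+_{H+1}(\eta')$. Lemma~\ref{compare} with $W=V\setminus Q_{0.7}$ gives a coupling in which w.h.p.\ $\eta'\le\eta$ off $Q_{0.8}$. W.h.p.\ $O_H(\eta)$ avoids $Q_{0.8}$, so it is contained in $O_H(\eta')$ and misses $\mathsf F_H$.

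For the second assertion we may assume that $j$ is large. Let $j\le i<h$ and $L_i=\lceil\lambda^{i+1}\rceil\le L$. Place a square of side $L_i$ in $\Lambda$, on its bottom side, so that $x$ is at distance at least $(1+\e/2)\beta\tau(0)N_i$ from the vertical sides of the square. The measure $\pi^0_\Lambda$ dominates the zero boundary measure in this square, for which the value of $H$ is $i+1$. By Proposition~\ref{shape}(ii), $O_i$ misses $\{x\}\times[N_i^{1/3+1/100},\frac23L_i]$ except with probability $Ce^{-ci^2}$. These segments and $\mathsf F_h$ cover the segment in the statement, and $O_j\subset O_i\subset O_h$. Summing over $i$ completes the proof.
\end{proof}

\subsection{The upper bound}
We push each line towards the side with a parabola. Schemes of this kind go back to the growth of droplets in~\cite{CLMST} and were refined in~\cite{CHKS,CL1,HKS}.

\begin{proposition}\label{confine}
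For $1\le j\le h$, $x\in I_h^\e$ and $s\ge1$,
\[
\mu\big(O_j\text{ meets }[x-w_j,x+w_j]\times[sv_j,\tfrac23L]\big)\le Ce^{-cs^{3/2}}+Ce^{-cj^2}\,.
\]
\end{proposition}
Since $O_j$ contains the outer boundary of $\Gamma_j$, this and Lemma~\ref{rough} imply \eqref{uptail}.

\begin{proof}
We may assume that $j$ is large. Write $[x\pm a]$ for $[x-a,x+a]$. Put $M_j(u)=\lfloor\sqrt{3uN_j}/\sigma\rfloor$ and
\[
q_j(u,x)=\mu\big(O_j\text{ meets }[x\pm M_j(u)/5]\times[u,\tfrac23L]\big)\,.
\]
Let $v_j\le u\le N_j^{1/3+1/100}$, $s=u/v_j$ and $M=M_j(u)$. We claim that for $x\in I_h^{\e/2}$,
\begin{equation}\label{descent}
q_j(u,x)\le C\max_{|x'-x|\le M}\big[q_j(2u,x')+q_{j-1}(u/2,x')\big]+Ce^{-cs^{3/2}}\,.
\end{equation}

Let $\eta\sim\mu$. Outside an event whose probability is bounded by the first term on the right, in the region $[x\pm M]\times[1,\frac23L]$ the set $O_j$ stays below $2u$ and $O_{j-1}$ stays below $u/2$.

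Let $\eta'\sim\nu_{j,1}$ be independent of $\eta$, translated horizontally by $x$, with $a_1=\lceil2.2u\rceil$. Its parabola $P$ descends to about $0.7u$, and is below $0.8u$ on $[x\pm M/4]$. Since $u^2/M\ge cs^{3/2}$, the line stays within $u/10$ of $P$ except with probability $Ce^{-cs^{3/2}}$. Take $r=\lceil N_j^{1/4}\rceil=o(u)$ and $W=[x\pm M]\times[u/2,10M]$. The defect sets named below are $r$-thin in $W$ except with probability $C|W|e^{-r}\le Ce^{-s^{3/2}}$.

On these events, consider a site in the collar of $W$. If its ordinate is at least $2u$, it is not in $O_j(\eta)$. So $\eta'\le j\le\eta$ there, unless it lies in $D^+_{j+1}(\eta')\cup D^-_j(\eta)$. If its ordinate is less than $2u$, it is below the line of $\eta'$ and not in $O_{j-1}(\eta)$. So $\eta'\le j-1\le\eta$ there, unless it lies in $D_j^+(\eta')\cup D^-_{j-1}(\eta)$. By Lemmas~\ref{union} and~\ref{compare} we can couple the fields so that, up to the above errors, $\eta'\le\eta$ on $U=[x\pm M/4]\times[0.8u,3u]$.

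If now $O_j(\eta)$ met $[x\pm M/5]\times[u,2u]$, it would contain a path of diameter $r$ in $U$ lying above the line of $\eta'$. This path would lie in $D_j^-(\eta')$, which is thin. This proves \eqref{descent}.

Now start from $x\in I_h^{3\e/4}$ and iterate \eqref{descent}. Stop a branch when it reaches a level $i$ and a height $u'>N_i^{1/3+1/100}$. Each step multiplies the ratio $u'/v_i$ by at least $2$, and a step that lowers the level multiplies it by at least $\lambda^{1/4}$. Before stopping, the ratio is at most $C\lambda^{j/100}$. So a branch has at most $Cj$ steps, and its levels stay above $j/2$. Its total horizontal displacement is $o(L)$, so the columns involved remain in $I^{\e/2}_h$. At the end of a branch, Lemma~\ref{rough} and a union bound over columns give $Ce^{-cj^2}$. Altogether
\[
q_j(sv_j,x)\le\sum_{n\ge0}C^{n+1}e^{-c(2^ns)^{3/2}}+C^{Cj}e^{-cj^2}\le C'e^{-cs^{3/2}}+C'e^{-cj^2/2}\,.
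\]
Since $M_j(sv_j)\ge w_j$, this proves the proposition when $sv_j\le N_j^{1/3+1/100}$. For larger $s$ it follows directly from Lemma~\ref{rough}.
\end{proof}

\subsection{The lower bound}
Here the difficulty is that the $h-j$ higher lines press $\Gamma_j$ against the side. We will show that once level $j+1$ is absent from a window, level $j$ is likely to be absent from a window smaller by an absolute factor. This suffices because $v_{j+1}/v_j$ is large.

The laws of $Z^{1,2}$, $\theta\in[0,1]$, depend continuously on $\theta$ and do not involve $\beta$. So there are absolute constants $K\ge2$ and $0<\kappa\le1/4$ such that, for all these $\theta$,
\begin{equation}\label{Kkappa}
\bbP\Big(\max Z^{1,2}<K-1,\ \min_{[-1,1]}Z^{1,2}>3K\kappa\Big)\ge0.9\,.
\end{equation}
Fix $x\in I_h^\e$ and let $W(u)=[x\pm2u^2/\sigma^2]\times[1,Ku]$. For $j\le h+1$ and $u\le v_j$, let $\cA_j(u)$ be the event that a path in $\{\eta\ge j\}\setminus W(u)$ leads from a site adjacent to $W(u)$ to distance at least $N_j^{3/4}$ from $(x,0)$. Put $p_j(u)=\mu(\cA_j(u))$. For large $j$ this distance is much larger than the window, so $\cA_j(u)$ increases with $u$.

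\begin{lemma}\label{recursion}
There is a constant $u_0$ such that for $j\le h$ and $u_0\le u\le v_j$,
\[
p_j(\kappa u)\le\tfrac14p_j(u)+p_{j+1}(u)+1/u\,.
\]
\end{lemma}
\begin{proof}
Let $\eta\sim\mu(\,\cdot\mid\cA_j(u))$. Let $\eta'\sim\nu^*_{j,1}$ be independent of it, translated horizontally by $x$, with $T=2$ in \eqref{regime}. Both are Gibbs in $W(u)$. Call $\eta'$ \emph{good} if
\begin{itemize}
\item $D_j^\pm(\eta')$ are $r$-thin in $W(u)$;
\item $A_j(\eta')$ contains the part of the collar of $W(u)$ along the top and the two vertical sides;
\item $A_j(\eta')$ is disjoint from $W(2\kappa u)$.
\end{itemize}
If $u_0$ is large, $\eta'$ is good with probability at least $7/8$. Indeed, along any sequence with $u\to\infty$ we may assume that $(u/v_j)^3$ converges, and then apply Corollary~\ref{wall}, \eqref{Kkappa} and Lemma~\ref{peierls}.

Let $\mathcal N$ be the event that $\{\eta>j\}$ is not $r$-thin in $W(u)$. A path in $\{\eta>\eta'\}$ cannot leave $W(u)$ through the bottom, because $\eta=0$ outside $\Lambda$. For good $\eta'$, in the other three parts of the collar we have $\{\eta>\eta'\}\subset\{\eta>j\}\cup D_j^-(\eta')$. Lemma~\ref{compare}, with the roles reversed, gives a coupling in which $\eta\le\eta'$ on $W(2\kappa u)$ except with probability $\frac18+\mu(\mathcal N\mid\cA_j(u))$.

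On $\cA_j(\kappa u)$, the set $\{\eta\ge j\}\cap W(2\kappa u)$ contains a path of diameter $r$. A good $\eta'$ has no such path. Therefore
\[
p_j(\kappa u)\le p_j(u)\big[\tfrac14+\mu(\mathcal N\mid\cA_j(u))\big]\le\tfrac14p_j(u)+\mu(\mathcal N)\,.
\]
Finally, if $\cA_{j+1}(u)$ fails then $\{\eta>j\}\cap W(u)\subset D^+_{j+1}$. Hence $\mu(\mathcal N)\le p_{j+1}(u)+Cu^3e^{-\sqrt u}$.
\end{proof}

\begin{proof}[Proof of \eqref{lowtail}]
Define the absolute constant $\alpha$ by $\kappa^\alpha=1/2$. If $\beta$ and $u_0$ are large, \eqref{spike} gives $(v_j/v_{j+1})^\alpha\le1/4$ whenever $v_j\ge u_0$. We claim that
\begin{equation}\label{power}
p_j(u)\le2(u/v_j)^\alpha+u_0/u\qquad\text{for all }1\le j\le h+1\text{ and }0<u\le v_j\,.
\end{equation}
This is trivial if $u\le u_0$ or $u\ge\kappa v_j$. It holds for $j=h+1$, since w.h.p.\ there is no long $(h+1)$-contour. In the remaining cases, suppose that \eqref{power} is known at $u'=u/\kappa$ for all levels. Lemma~\ref{recursion} yields
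\[
p_j(u)\le\big(\tfrac14+\tfrac14\big)\,2(u'/v_j)^\alpha+\tfrac94\,u_0/u'\le2(u/v_j)^\alpha+u_0/u\,.
\]
So \eqref{power} follows by downward induction on the scale.

W.h.p.\ $\Gamma_j$ surrounds $Q_{0.8}$. If in addition $\rho^-_j(x)<u$, where $u_0\le u\le v_j$, then the inner boundary of $\Gamma_j$ realizes $\cA_j(u)$. Since $\rho_j^-\ge1/2$, we may assume $s\le2v_j$. Then $u=v_j/\sqrt s$ satisfies $u\ge\sqrt s/2$, and \eqref{power} gives
\[
\mu\big(\rho_j^-(x)<v_j/s\big)\le2s^{-\alpha/2}+2u_0s^{-1/2}+Ce^{-c(\log L)^2}\le Cs^{-c}\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

Translate so that $x_L=0$. Write $v=v_h$, $w=w_h$ and
\[
\varrho_i^\pm(t)=v^{-1}\rho^\pm_{h+1-i}(tw)\,.
\]
Let $\eta\sim\mu$. We compare it with an independent $\eta'\sim\nu^*_{h,k}$ in the regime \eqref{regime} with $u=v$, so that $\theta=1$. The parameters $k$ and $T$ stay fixed as $L\to\infty$. We may assume that the rescaled lines of $\eta'$ converge almost surely to $Z=Z^{k,T}$. By Lemma~\ref{peierls}, with probability tending to one the finitely many sets $D^\pm_l$ used below are $r$-thin in the relevant rectangles, and we take this for granted. By Lemma~\ref{rough} we may also assume that $\rho^+_{h+1-i}\le M/2$ on $[-T_0w,T_0w]$ for all $i\le k$.

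\subsection{Bounding the lines from below}

\begin{lemma}\label{below}
Let $\delta>0$, $k\ge n$ and $T\ge T_0+2$. There is a coupling in which, with probability tending to one, $\varrho_i^-\ge Z_i-\delta$ on $[-T_0,T_0]$ for all $i\le n$.
\end{lemma}
\begin{proof}
Both fields are Gibbs in $W=R\cap\{y\ge1\}$. A path in $\{\eta>\eta'\}$ cannot leave $W$ through the bottom, because $\eta=0$ outside $\Lambda$. The function $Z_1$ is continuous and negative at $\pm T$. So with probability tending to one, the collar of $W$ along the top and the vertical sides lies in $A_h(\eta')$. There $\{\eta>\eta'\}\subset D^+_{h+1}(\eta)\cup D_h^-(\eta')$. By Lemmas~\ref{union} and~\ref{compare}, there is a coupling in which, with probability tending to one,
\[
\eta\le\eta'\quad\text{on}\quad U=[-(T-1)w,(T-1)w]\times[1,M]\,.
\]
Let $l=h+1-i$, and take a point of $\Gamma_l$ with $|x|\le T_0w$ and $y\le M/2$. Next to it starts a path of diameter $r$ in $U$ on which $\eta\ge l$, and hence $\eta'\ge l$. This path is not contained in the thin set $D_l^+(\eta')$, so it meets $A_l(\eta')$. The point is therefore within distance $r+1=o(v)$ of the region above the $i$-th line of $\eta'$. The continuity of $Z_i$ concludes the proof.
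\end{proof}

\subsection{Bounding the lines from above}

\begin{lemma}\label{above}
Let $\delta>0$. If $T$ is large enough, and then $k$ is large enough, there is for all large $L$ a coupling in which, with probability at least $1-5\delta$, $\varrho_i^+\le Z_i+4\delta$ on $[-T_0,T_0]$ for all $i\le n$.
\end{lemma}
\begin{proof}
\emph{Step 1: choice of the parameters.} All statements on the sets $O_l=O_l(\eta)$ refer to the region $y\le\frac23L$. By Proposition~\ref{confine} and \eqref{spike}, for fixed $t$, $i$ and $a\ge2\lambda^{-i/3}$,
\begin{equation}\label{deep}
\limsup_{L\to\infty}\mu\big(O_{h-i}\text{ reaches height }av\text{ over }[tw\pm w]\big)\le C\lambda^{2i/3}\exp\big(-ca^{3/2}\lambda^{i/2}\big)\,.
\end{equation}
First choose $K$ and $k_0\ge n$ so that, for each fixed $t$ and large $L$, with probability at least $1-\delta$
\begin{equation}\label{ends}
O_h\text{ stays below }Kv\ \text{ and }\ O_{h-k_0}\text{ stays below }\delta v\quad\text{over }[tw\pm w]\,.
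\end{equation}
Next choose $T$ so that, for every $k\ge k_0$, with probability at least $1-\delta$
\begin{equation}\label{times}
\text{there are integers }t_-,t_+\text{ with }T_0+2\le\pm t_\pm\le T-2\text{ and }Z_{k_0}(t_\pm)>K\,.
\end{equation}
This holds for all large $T$. Indeed, by \eqref{sandwich} and Proposition~\ref{ciw}, the top $k_0$ lines of $Z$ dominate independent copies of $X^{k_0,1}$ placed on disjoint subintervals of $[-T+1,T-1]$ with integer midpoints. In each copy, the lowest line exceeds $K$ at the midpoint with a fixed positive probability. Finally, using \eqref{deep} again, choose $k\ge k_0$ so that for large $L$, with probability at least $1-\delta$
\begin{equation}\label{bottom}
O_{h-k}\text{ stays below }\delta v\quad\text{over }[-Tw,Tw]\,.
\end{equation}
Select $t_\pm$ as functions of $Z$. They are independent of $\eta$ and take finitely many values. So with probability at least $1-4\delta$ we have \eqref{times}, \eqref{bottom}, and \eqref{ends} at both $t=t_\pm$.

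\smallskip
\emph{Step 2: comparison.} Translate the picture of $\eta'$ by the vector $(0,d)$, where $d=\lceil2\delta v\rceil$. Both fields are now Gibbs in $W=[-M,M]\times(d,10M]$. Let
\[
U=[-(T_0+1)w,(T_0+1)w]\times[3\delta v,M]\,,\qquad Q=[t_-w,t_+w]\times(d,2M]\,.
\]
Any path from $U$ to $W^c$ crosses the collar of $Q$. On the events of Step~1, and up to probability $o(1)$, each site of this collar is of one of three kinds.
\begin{itemize}
\item It lies along the bottom. Then it is below the $k$-th line of $\eta'$, since $Z_k>0$ on $[t_-,t_+]$. It is not in $O_{h-k}$, by \eqref{bottom}.
\item It lies along a vertical side, at height less than $Kv$. Then it is below the $k_0$-th line of $\eta'$, by \eqref{times}. It is not in $O_{h-k_0}$, by \eqref{ends}.
\item It lies along a vertical side at height at least $Kv$, or along the top. Then it is not in $O_h$, by \eqref{ends} or by Lemma~\ref{rough}.
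\end{itemize}
Take $l=h-k$, $h-k_0$ or $h$ in the respective cases. By \eqref{defects}, $\eta'\le l\le\eta$ at the site unless it belongs to $D^+_{l+1}(\eta')\cup D_l^-(\eta)$. So in the collar, $\{\eta'>\eta\}$ is covered by six thin sets. Lemmas~\ref{union} and~\ref{compare} give a coupling in which $\eta'\le\eta$ on $U$ with probability at least $1-4\delta-o(1)$.

Now let $l=h+1-i$ with $i\le n$, and take a point of $\Gamma_l$ with $|x|\le T_0w$ and $4\delta v\le y\le M/2$. Next to it starts a path of diameter $r$ in $U\cap O_l$, on which $\eta'\le\eta<l$. This path is not contained in $D_l^-(\eta')$, so one of its sites is below the $i$-th line of $\eta'$. Hence $y\le d+v(Z_i(x/w)+o(1))$. Since $Z_i>0$ on $[-T_0,T_0]$, points with $y<4\delta v$ satisfy the asserted bound as well.
\end{proof}

\subsection{Conclusion}
Restrict all ensembles to their top $n$ lines on $[-T_0,T_0]$, and let $\delta>0$. By Proposition~\ref{ciw}, for large $k$ and $T$ each of $X^{k,T-1}$ and $X^{k,T}$ can be coupled with $X$ so as to be uniformly close to it with probability close to one. Combine this with \eqref{sandwich} and Lemmas~\ref{below} and~\ref{above}, and glue the couplings along $\eta$. For large $L$ we obtain two copies $X',X''$ of $X$ such that, with probability at least $1-\delta$,
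\[
X'_i-\delta\le\varrho_i^-\le\varrho^+_i\le X''_i+\delta\qquad\text{on }[-T_0,T_0]\text{, for all }i\le n\,.
\]
Let $\delta\to0$ slowly with $L$. The pairs $(X',X'')$ are tight. In any limit point $X'\le X''$, and the two components have the same law, so they are equal almost surely. Thus $X''-X'\to0$ uniformly, in probability. The same then holds for $\varrho^\pm-X'$, which proves Theorem~\ref{thm1}.\qed

\appendix
\section{Proof of Proposition~\ref{one}}

We use the low temperature Ornstein--Zernike decomposition, as in~\cite{CIV,DKS,IST}. Details are included because we need a free endpoint and an area tilt. Write $N=N_j$, and note that $M\log^2M=o(N)$ and $M^3/N^2=o(\sqrt M)$.

\subsection{The weight of the line}
The line $\gamma$ runs from $(-M-\frac12,a_1+\frac12)$ to $(M+\frac12,b_1+\frac12)$. Integration by parts shows that $(M+\frac12)b_1-|R^-_\gamma|$ equals $\int_\gamma x\,dy$ plus a constant. Let $\mathbb S=[-M,M]\times\Z$. If $|\gamma|\le5M$, then $\gamma$ stays at distance of order $M$ from the top and bottom of $R$. For such lines, \eqref{nu} and Proposition~\ref{expansion} give $\nu_{j,1}(\gamma)\propto(1+o(1))\mathsf w(\gamma)$, where
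\[
\mathsf w(\gamma)=\exp\Big(-\beta|\gamma|+\sum_{G\subset\mathbb S}\phi(G;\gamma)+\frac1N\int_\gamma x\,dy\Big)\,.
\]
Longer lines have total relative weight at most $e^{-M}$, both for $\nu_{j,1}$ and for $\mathsf w$. To see this, compare with the straight line, whose length is $2M+1$. There are at most $4^\ell$ lines of length $\ell$. The sum of the $\phi$ is at most $|\gamma|$ in absolute value, and $Z(\gamma)\le\hat Z(\gamma)$. All the remaining factors are $e^{o(|\gamma|)}$. We may thus take the law of $\gamma$ proportional to $\mathsf w$ on all lines crossing $\mathbb S$, and set $a_1=0$.

\subsection{Renewal structure}
For connected $G$, let $\epsilon(G)=e^{-(\beta-\beta_0)d(G)}$, and let $n(G,\gamma)$ be the number of bonds of $\gamma$ within distance $1$ of $G$. Then $\sum_G\epsilon(G)n(G,\gamma)=(\beta'-\beta)|\gamma|$ for a constant $\beta'\ge\beta$. Define
\[
\psi(G;\gamma)=\exp\big(\phi(G;\gamma)\one_{G\subset\mathbb S}+\epsilon(G)n(G,\gamma)\big)-1\,.
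\]
This vanishes if $n(G,\gamma)=0$, and $0\le\psi\le e^{-\beta d(G)/2}$ for large $\beta$. Expanding $\prod_G(1+\psi)$ gives
\[
\mathsf w(\gamma)=e^{\frac1N\int_\gamma x\,dy}\,e^{-\beta'|\gamma|}\sum_{\mathcal G}\prod_{G\in\mathcal G}\psi(G;\gamma)\,,
\]
where $\mathcal G$ ranges over finite families of connected sets. So $\gamma$ is the marginal of a positive measure on pairs $(\gamma,\mathcal G)$.

An integer $x\in[-M,M]$ is a \emph{cut} if $\gamma$ crosses $\{x\}\times\mathbb R$ only once, and no $G\in\mathcal G$ is within distance $2$ of this vertical line. The cuts split the pair into a first piece, some inner pieces and a last piece. Pieces occupy disjoint vertical strips, so they can be concatenated freely, and each $\psi(G;\gamma)$ depends only on the piece containing $G$. For a piece $\omega$, let $(\sx,\sy)$ be its displacement and $\ell$ its length, and put
\[
q(\omega)=e^{-\beta'(\ell-\sx)}\prod_{G\in\omega}\psi(G;\gamma)\,,\qquad \mathsf e(\omega)=\ell-\sx+\sum_{G\in\omega}d(G)\,.
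\]
Each column inside a piece is crossed at least three times or lies within distance $2$ of some $G$. Hence $\ell\le1+2\mathsf e$. Up to translation, the number of pieces with a given value of $\mathsf e$ is therefore at most exponential in $\mathsf e$, with an absolute rate. Since $q\le e^{-\beta\mathsf e/2}$, for large $\beta$ we get
\[
\sum_{\omega:\,\mathsf e(\omega)\ge1}q(\omega)e^{3\ell(\omega)}\le\tfrac12
\]
for each type of piece. The same count shows that the pairs with no cut have relative weight at most $e^{-M}$, and we discard them.

The only inner piece with $\mathsf e=0$ is the horizontal unit step, which has $q=1$. So there is $\chi\in[0,1]$ for which $p(\omega)=q(\omega)e^{-\chi\sx}$ is a probability on inner pieces. The same formula defines finite nonzero measures $p_{\rm f}$ and $p_{\rm l}$ on first and last pieces. None of these depends on $M$, and all integrate $e^{3\ell}$. The widths add up to $2M+1$. Hence the weight of a pair is proportional to $e^{\frac1N\int_\gamma x\,dy}$ times the product of the $p_{\rm f}$, $p$ and $p_{\rm l}$ weights of its pieces.

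\subsection{Absorbing the tilt}
By the implicit function theorem, the equation
\begin{equation}\label{F}
\sum_\omega p(\omega)e^{s\sy-F(s)\sx}=1
\end{equation}
defines an analytic function $F$ near $0$, with $F(0)=0$. Let $\bbQ$ be the law of the following Markov chain of pieces. The piece $\omega_0$ has law proportional to $p_{\rm f}$. If $\omega_{i-1}$ ends at abscissa $t_{i-1}\le M$, then $\omega_i$ has the law given by the summand in \eqref{F} with $s=t_{i-1}/N$. The chain stops once $t_i>M$, which takes at most $2M+2$ steps. Define a measure on pairs by
\[
\bbQ^\circ(\omega_0,\dots,\omega_n,\omega_*)=\bbQ(\omega_0,\dots,\omega_n)\,p_{\rm l}(\omega_*)\,\one\{t_n+\sx(\omega_*)=M+\tfrac12\}\,.
\]
Given a run of the chain and $\omega_*$, at most one $n$ contributes. So $\bbQ^\circ$ is a restriction of $\bbQ\otimes p_{\rm l}$.

Let $\ell_{\max}$ be the largest length of a piece. Then
\[
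\int_\gamma x\,dy=\sum_{i=1}^nt_{i-1}\sy_i+O(M\ell_{\max})\,,\qquad\sum_{i=1}^nF\Big(\frac{t_{i-1}}N\Big)\sx_i=\int_{-M}^MF\Big(\frac tN\Big)dt+O\Big(\frac{M\ell_{\max}}N\Big)\,.
\]
The law of the pair is thus proportional to $e^\Xi\,\bbQ^\circ$, with $|\Xi|\le CM\ell_{\max}/N$. Since
\begin{equation}\label{lmax}
\bbQ^\circ(\ell_{\max}>z)\le CMe^{-z}\,,
\end{equation}
we have $e^\Xi-1\to0$ in $L^2(\bbQ^\circ)$.

Run the chain until the first $t_i\ge M-2\log^2M$. With probability tending to one, this $t_i$ is at most $M-\log^2M$. The remaining steps are within $O(M\log^2M/N)=o(1)$ in total variation of i.i.d.\ samples from $p$. Since $p(\sx=1)>0$, the renewal theorem shows that, for each fixed $d\ge0$, the conditional probability of visiting $M-d$ tends to $1/\mathbb E_p\sx$, uniformly. So the mass of $\bbQ^\circ$ tends to a positive constant. Moreover, after normalization, the law of the initial part under $\bbQ^\circ$ is within $o(1)$ of its law under $\bbQ$. By \eqref{lmax}, the rest of the line has length $O(\log^4M)$ with probability tending to one.

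\subsection{Conclusion}
Differentiating \eqref{F} shows that
\[
\cM_n=\sum_{i=1}^n\big(\sy_i-F'(t_{i-1}/N)\,\sx_i\big)
\]
is a $\bbQ$-martingale. Its increments have uniformly bounded conditional exponential moments.

We claim that $F'(0)=\mathbb E_p\sy/\mathbb E_p\sx$ vanishes. Everything above applies with $N=\infty$, that is, with no floor and no weight on $b_1$. In that model $b_1/(2M)\to F'(0)$ in probability. The map $\eta_{(x,y)}\mapsto2j-1-\eta_{(x,1-y)}$ shows that $b_1$ has a symmetric law, which proves the claim.

Set $\sigma^2=F''(0)=\mathbb E_p\sy^2/\mathbb E_p\sx>0$. Then $F'(s)=\sigma^2s+O(s^2)$. So every point $(x,y)$ of a piece that starts or ends at abscissa $t_n$ satisfies
\begin{equation}\label{approx}
|y-P(x)-\cM_n|\le C\big(\ell_{\max}+M^3/N^2\big)\,.
\end{equation}

For (a) we may assume $\sqrt M\le z\le M$. The exponential maximal inequality for martingales gives $\bbQ(\max_n|\cM_n|>z/2)\le2e^{-cz^2/M}$. Together with \eqref{lmax} and \eqref{approx}, this proves the bound under $\bbQ^\circ$. The Cauchy--Schwarz inequality takes care of the factor $e^\Xi$.

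For (b), under $\bbQ$ the conditional variances of the increments of $\cM$ tend uniformly to $\mathbb E_p\sy^2$, and $\max_n|t_n+M-n\,\mathbb E_p\sx|/M\to0$ in probability. By the martingale invariance principle, $\cM_n/(\sigma\sqrt M)$, as a function of $t_n/M$, converges to a standard Brownian motion. The previous subsection and \eqref{approx} transfer this to the line.\qed

\end{document}
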